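\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\def\R{{\bf R}}
\def\C{{\bf C}}
\def\Z{{\bf Z}}
\def\HH{{\bf H}}
\def\W{{\cal W}}
\def\db{\bar\partial}
\def\re{\mathop{\rm Re}}
\def\im{\mathop{\rm Im}}
\def\res{\mathop{\rm Res}}
\def\sect#1{\vskip3mm\begin{center}{\bf #1}\end{center}\vskip3mm}
\begin{document}

\begin{center}
{\large The least Willmore energy of tori in a given conformal class}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\sect{\S 1. Introduction}

In \cite{T} Taimanov proposed to bound the Willmore functional
$\W=\int|H|^2d\mu$ in each conformal class of tori by means of the spectrum of
a Dirac operator. He expected the minima to have spectral genus at most two.
We solve this problem, in every conformal class, for a family of tori in $\R^4$
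which contains all tori in $\R^3$. The article contains

-- a determinant of the Dirac operator which is nonnegative at real multipliers
and whose order of growth is $\W/2\pi$ (\S\S 2--3);

-- a construction of comparison curves by Hele-Shaw growth (\S 4);

-- a sharp lower bound for the norm of the potential, obtained from the
residue theorem on these curves (\S 5).

In \S 6 these results are applied to the Willmore functional.

Let $T=\C/\Lambda$ have area one and let $\Gamma=i\Lambda$ be the dual lattice.
The normal bundle of a conformal immersion $f:T\to\R^4$ is {\it holomorphically
trivial} if it has an orthonormal frame $n_1,n_2$ for which both coefficients of
the form $\langle dn_1,n_2\rangle$ have mean zero on $T$. This condition is
M\"obius invariant. It holds for all tori in $\R^3$ or $S^3$ and for all
Lagrangian tori in $\C^2$.

For each of the three nonzero classes $\kappa\in\frac12\Gamma/\Gamma$ consider the
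torus $T_\kappa=\C/(2\Gamma+2\kappa\Z)$ of area $2$, a double cover of $\C/\Gamma$.
Two of its points of order two, $A$ and $B$, lie over $\kappa$. The third, $C$,
lies over $0$. For $0<t<2$ let $\varphi_t$ be the least nonnegative lower
semicontinuous function on $T_\kappa$ with
\begin{equation}
\partial\db\varphi\le 1-t\delta_0,\qquad \partial\db=\Delta/4 .
\label{obst}
\end{equation}
The set $\Omega_t=\{\varphi_t>0\}$ is the Hele-Shaw domain of area $t$ grown from
the origin. Put
$$
t_\kappa=\sup\{t<2:\ A\notin\Omega_t\ \mbox{or}\ B\notin\Omega_t\},
\qquad w(T)=4\pi\min_{\kappa\ne0}t_\kappa .
$$
Let $\wp,\zeta$ be the Weierstrass functions of $T_\kappa$, and let $\eta$ be the
constant for which $\zeta(z)-\eta z-\pi\bar z/2$ is periodic.

\begin{theorem}
Let $f:T\to\R^4$ be a smooth conformal immersion with holomorphically trivial
normal bundle.

1) We have $\W(f)\ge w(T)$.

2) If $w(T)<8\pi$, equality is attained by an embedded torus of this kind. Every
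$f$ attaining it is finite-zone. Its spectral curve is the Schottky double of one of
the domains $\Omega_{t_\kappa}$ and has genus at most two.

3) We have $w(T)=8\pi$ if and only if, for each of the three $\kappa$,
\begin{equation}
\min\{|\wp(A)+\eta|,\ |\wp(B)+\eta|\}\le\pi/2 .
\label{crit}
\end{equation}
In this case $w(T)$ is the energy of the branched double cover of a round sphere by $T$.
\end{theorem}

The bound $\W\ge2\pi^2$ is due to Marques and Neves in $\R^3$ \cite{MN} and to Ni
and Wang in $\R^n$ \cite{NW}. In a fixed conformal class, minimizers are known to
exist below $8\pi$ (see \cite{KS,HP}). They have been identified for some classes
close to the square one \cite{NS,HN}. Rectangular classes are studied in
\cite{HHN}, and \cite{HP} is a survey.

The closest work is Schmidt's preprint \cite{S}. It minimizes the energy over
spectral curves of real potentials having a fourfold point, and claims a lower bound
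in every conformal class of tori in $\R^3$, sharp for rectangular classes. According to
\cite{HP}, its ideas have yet to be made precise. Schmidt conjectured that his bound is the
true minimum in $\R^4$. We expect his function to be $w$, although we have not compared the
formulas. Theorem 1 proves this conjecture, with $w$ as the function, for
holomorphically trivial normal bundles. For other normal bundles we leave it open.

The reduction to a fourfold point is Schmidt's, but no result of \cite{S} is used.
Our proof needs neither the existence of minimizers nor a deformation theory of
spectral curves. It rests on the observation that all the conditions imposed on the
determinant are convex, so that a single dual identity gives a global bound. This
resembles the linear programming bounds of \cite{CE}.

\sect{\S 2. The Dirac operator of a torus}

This paragraph recalls, in coordinates, a construction from quaternionic function
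theory \cite{FLPP}. For a smooth potential $U:T\to\C$ consider the Dirac equation
\begin{equation}
\db\psi_1=U\psi_2,\qquad \partial\psi_2=-\bar U\psi_1 .
\label{dirac}
\end{equation}
For $\psi=\psi_1-j\psi_2\in\HH$ it reads $\db\psi=Uj\psi$, where
$\db=\frac12(\partial_x+i\partial_y)$ acts from the left. Solutions can therefore be
multiplied by quaternions from the right.

A solution has {\it quasimomentum} $(u,v)\in\C^2$ if
$e^{-\pi i(u\bar z+vz)}(\psi_1,\psi_2)$ is periodic. Quasimomenta lie in
$$
M=\C^2/\{(\gamma,\bar\gamma):\gamma\in\Gamma\},
$$
and those of nonzero solutions form the {\it spectrum}. On $M$ we have the involutions
$$
\sigma(u,v)=(-u,-v),\qquad \iota(u,v)=(\bar v,\bar u),\qquad \rho=\sigma\iota .
$$
The fixed points of $\rho$ are given by $u+\bar v\in\Gamma$ and are called {\it real}.
For $\kappa\in\frac12\Gamma/\Gamma$ we write $\kappa$ also for the real point
$(\kappa,\bar\kappa)$. These four points correspond to the multipliers $\pm1$.
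Let $K_\kappa$ be the space of solutions with quasimomentum $\kappa$.

\begin{lemma}
To every $f$ as in Theorem 1 there correspond $U$ and $\kappa$ such that
$\dim_\C K_\kappa\ge4$ and $\W(f)=4\int_T|U|^2$.
\end{lemma}

The spectrum of this $U$ is what we call the spectrum of $f$. Its normalization is
the spectral curve.

A proof of Lemma 1.

Let $e_1=f_x/|f_x|$ and $e_2=f_y/|f_y|$. After changing the sign of $n_2$ if necessary,
we can write
$$
(e_1,e_2,n_1,n_2)=\lambda^{-1}(1,i,j,k)\mu,
$$
where $\lambda,\mu:\C\to S^3$ are periodic up to a common sign. Write
$d\lambda\,\lambda^{-1}=i\alpha+aj$ and $d\mu\,\mu^{-1}=i\beta+a'j$, with real forms
$\alpha,\beta$ and complex forms $a,a'$. Then
\begin{equation}
\langle de_1,e_2\rangle=\beta-\alpha,\qquad \langle dn_1,n_2\rangle=-\alpha-\beta .
\label{conn}
\end{equation}
The first form is $*d\log|f_x|$ and has mean zero. Hence $\alpha$ has mean zero,
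and $i\alpha_{\bar z}=-\db h$ for some $h:T\to\C$.

Put $N=\lambda^{-1}i\lambda$. If $\phi_y=N\phi_x$, then $\psi=e^h\lambda\phi$ solves
(\ref{dirac}) with $U=e^{h-\bar h}a_{\bar z}$. Taking $\phi=1$ and $\phi=f$ gives two
solutions which are independent over $\HH$.

Finally, $\Delta f=(N_y+NN_x)f_x$, so that
$$
|H|^2|f_x|^2=\tfrac14|N_y+NN_x|^2=4|a_z|^2 .
$$
The form $a\wedge\bar a$ is a constant multiple of $d\alpha$. Hence
$\int|a_z|^2=\int|a_{\bar z}|^2$. This proves the lemma.

\begin{lemma}
If $\dim_\C K_\kappa\ge4$ and $4\int_T|U|^2<8\pi$, then there is a conformal embedding
$f:T\to\R^4$ with holomorphically trivial normal bundle and $\W(f)=4\int_T|U|^2$.
\end{lemma}

A proof of Lemma 2.

The Pl\"ucker inequality of \cite{FLPP}, for one section of a bundle of degree zero,
says that a nonzero $\psi\in K_\kappa$ has at most $\pi^{-1}\int|U|^2$ zeros, counted
with their orders of vanishing. So here it has at most one simple zero.

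Fix a quaternionic plane in $K_\kappa$. At each point of $T$ exactly one line of this
plane vanishes, since otherwise some element would have a double zero. The resulting
smooth map $T\to\HH P^1$ is not onto. Hence the plane has a basis $\psi,\psi f$ in which
$\psi$ has no zeros.

Equation (\ref{dirac}) gives $f_y=\psi^{-1}i\psi f_x$, so $f$ is conformal. For each $p$
the solution $\psi\cdot(f-f(p))$ has only one simple zero, so $f$ is an embedding.
For $\lambda=\psi/|\psi|$ we have $i\alpha_{\bar z}=-\db\log|\psi|$ and $a_{\bar z}=U$.
Now (\ref{conn}) and the above computation of $\W$ prove the lemma.

\sect{\S 3. The determinant}

Put $r=|u-\bar v|$. Let $M_\varepsilon\subset M$ be the set on which $u$ and $\bar v$
are at distance at least $\varepsilon$ from $\Gamma$.

\begin{definition}
A meromorphic function $R$ on $M$ is admissible of mass $t$ if the following holds
for every small $\varepsilon>0$.

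a) Its poles are at most simple and lie along $u\in\Gamma$ and $\bar v\in\Gamma$.

b) $R\ge0$ at the real points outside these lines.

c) $R=r^{2t}(1+o(1))$ as $r\to\infty$ in $M_\varepsilon$.

d) For large $v$ with ${\rm dist}(\bar v,\Gamma)\ge\varepsilon$, the zero $u(v)$ of
$uR$ in $|u|<\varepsilon$ satisfies $v\,u(v)\to t/\pi$.
\end{definition}

The zero in d) is unique and simple by a), c) and the argument principle. By the
maximum principle,
\begin{equation}
uR=(u-u(v))\,|v|^{2t}(1+o(1))\qquad(|u|\le\varepsilon).
\label{tube}
\end{equation}
Condition b) implies $R\circ\rho=\bar R$. The {\it numerator} of $R$ at a point is the
holomorphic germ obtained by multiplying $R$ by those factors $u-\gamma$ and
$v-\bar\gamma'$, with $\gamma,\gamma'\in\Gamma$, which vanish there.

\begin{lemma}
Let $\nu$ be a $\Gamma$-periodic measure of mass $t$ per cell which has a bounded
density or is the counting measure of $\Gamma$. Then the limit
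$$
I_\nu(u,v)=\lim_{N\to\infty}\Big(\int_{|z-c|<N}\frac{d\nu(z)}{(z-u)(\bar z-v)}
-2\pi t\log N\Big)
$$
exists and does not depend on $c$. Here $u\ne\bar v$ in the first case and
$u,\bar v\notin\Gamma$ in the second. Moreover $I_\nu=-2\pi t\log r+o(1)$ as
$r\to\infty$ in $M_\varepsilon$.
\end{lemma}

A proof of Lemma 3.

Changing the disc in a boundary layer of bounded width changes the integral by
$O(1/N)$. For $d\nu=t\,dxdy$, polar coordinates about $u$ give exactly $-2\pi t\log r$.

The difference $d\nu-t\,dxdy$ has mass zero in each cell. So a cell away from $u$ and
$\bar v$ contributes
$$
O(|z-u|^{-2}|z-\bar v|^{-1}+|z-u|^{-1}|z-\bar v|^{-2}).
$$
These terms are summable, and for large $r$ their sum is $O(r^{-1}\log r)$. The cells
near $u$ and $\bar v$ contribute $O(1/r)$. This proves the lemma.

\begin{proposition}
For every smooth $U$ there is an admissible function $R$ of mass
$t=\pi^{-1}\int_T|U|^2$ whose numerator vanishes exactly on the spectrum. Its order of
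vanishing at a point is at least the complex dimension of the space of solutions.
\end{proposition}

A proof of Proposition 1.

Write $e_\gamma=e^{\pi i(\gamma\bar z+\bar\gamma z)}$ and $U=\sum U_\delta e_\delta$.
On $L^2(T)$ let ${\cal A}=(\db+\pi iu)^{-1}$ and ${\cal B}=(\partial+\pi iv)^{-1}$.
Let $\Pi$ be the projection onto the $e_\gamma$ with $|\gamma-c|<N$. We define
$$
R=\lim_{N\to\infty}N^{2t}\det(1+K_N),\qquad K_N=\Pi{\cal A}U\Pi{\cal B}\bar U\Pi .
$$

{\it Convergence and c).} We have $\det(1+K_N)=\det_2(1+K_N)\,e^{{\rm tr}K_N}$, where
the regularized determinant $\det_2$ is continuous in the Hilbert--Schmidt norm. The
quantity
$$
\|{\cal A}U{\cal B}\|_{HS}^2=\pi^{-4}\sum_\delta|U_\delta|^2\sum_\gamma
|u+\gamma|^{-2}|\bar v+\gamma-\delta|^{-2}
$$
is finite, and it tends to zero as $r\to\infty$ in $M_\varepsilon$. Further,
$$
{\rm tr}\,K_N=-\pi^{-2}\sum_\delta|U_\delta|^2\sum_\gamma
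\frac1{(u+\gamma)(v+\bar\gamma-\bar\delta)},
$$
where $\gamma$ and $\gamma-\delta$ lie in the disc. For fixed $(u,v)$ the inner sum
differs from $2\pi\log N$ by $O(1+|\delta|)$, and the $U_\delta$ decay rapidly.
Therefore
$$
R={\det}_2(1+{\cal A}U{\cal B}\bar U)\,
\exp\Big(-\pi^{-2}\sum_\delta|U_\delta|^2I(u,v-\bar\delta)\Big),
$$
where $I$ corresponds to the counting measure. This does not depend on $c$, so $R$ is
$\Gamma$-periodic. The function $I+2\pi\log(1+r)$ is bounded in $M_\varepsilon$.
Hence Lemma 3 and dominated convergence give c).

{\it Condition b).} Let $u+\bar v=\gamma_0$ and take $c=-\gamma_0/2$. The conjugation
$\phi\mapsto e_{-\gamma_0}\bar\phi$ commutes with $\Pi$ and interchanges ${\cal A}U$ with
${\cal B}\bar U$. Thus $K_N=L\bar L$ for a complex matrix $L$. The number
$\det(1+L\bar L)$ is the complex determinant of the quaternionic matrix $1+Lj$, so it
is nonnegative.

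{\it Condition a) and the zeros.} The determinant $\det(1+K_N)$ is the quotient of the
determinants of the truncated system (\ref{dirac}) for the potentials $U$ and $0$.
Near a given point of $\C^2$ choose $N_0$ so large that the block of the modes
$|\gamma|\ge N_0$ is invertible, uniformly in $N$. By the computation above, this block
contributes a holomorphic factor $E$ without zeros. Let $S(u,v)$ be its Schur complement,
a finite holomorphic matrix. Then
$$
R=E\cdot\det S\cdot\prod_{|\gamma|<N_0}(u+\gamma)^{-1}(v+\bar\gamma)^{-1}.
$$
The kernel of $S$ is isomorphic to the space of solutions, and $\det S$ vanishes to
order at least $\dim\ker S$.

{\it Condition d).} At $(u(v),v)$ there is a periodic $\phi\ne0$ with
$$
(\db+\pi iu)\phi=-U{\cal B}\bar U\phi .
$$
If the constant mode is omitted from ${\cal A}$, then $\|{\cal A}U{\cal B}\|\to0$
uniformly for $|u|\le\varepsilon$. So we may normalize $\phi=1+o(1)$ in $L^2$. Taking
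means gives $\pi iu=-\langle\bar U\phi,{\cal B}^*\bar U\rangle$. Since
$\overline{\pi iv}\,{\cal B}^*\bar U\to\bar U$ in $L^2$, we obtain
$\pi^2uv\to\int|U|^2$.

This proves Proposition 1.

\sect{\S 4. Comparison curves}

{\bf 4.1. Quadrature surfaces.}

\begin{definition}
A quadrature surface is a compact connected Riemann surface $X_-$, possibly with
boundary, together with a holomorphic map $u:X_-\to\C/\Gamma$, a function $m$ and a
holomorphic involution $\sigma$, such that

1) $m=0$ on $\partial X_-$;

2) $v=\bar u-m$ is locally meromorphic, and its only pole is a simple one at an interior
point $\infty_-$, where $u=0$ and $du\ne0$;

3) $u\circ\sigma=-u$ and $m\circ\sigma=-m$.
\end{definition}

Let $X=X_-\cup X_+$ be the Schottky double, $\iota$ its reflection, and
$\infty_+=\iota\infty_-$. If $\partial X_-$ is empty, then $X$ has two components. By
reflection, $k=(u,v)$ extends to a proper holomorphic map
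$X\setminus\{\infty_\pm\}\to M$ which commutes with $\sigma$ and $\iota$. A nontrivial
holomorphic involution of $X_-$ fixes no boundary point. Hence $\rho=\sigma\iota$ has no
fixed points on $X$.

Let $\nu(z)$ be the number of points of $X_-$ over $z$, counted with multiplicity and
with weight $\frac12$ on the boundary. Let $t_*=\int_{\C/\Gamma}\nu$ be the area of $X_-$.

\begin{proposition}
There is an admissible function $R_*$ of mass $t_*$ whose numerator is a reduced
equation of $Y=k(X\setminus\{\infty_\pm\})$. The map $k$ is the normalization of $Y$.
\end{proposition}

A proof of Proposition 2.

We use a periodic version of the exponential transform of Gustafsson, Putinar and
Tkachev (see \cite{GT}). For $u\ne\bar v$ put
$$
Q(u,v)=\prod_{P\in X_-,\ u(P)=u}\Big(1-\frac{m(P)}{\bar u-v}\Big),\qquad
R_*=e^{-I_\nu/\pi}\,Q\cdot\overline{Q\circ\iota}.
$$
Each factor of $Q$ equals $(v(P)-v)/(\bar u-v)$. On the other hand,
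$$
\partial_{\bar u}(-I_\nu/\pi)=\nu(u)/(\bar u-v).
$$
So $R_*$ is meromorphic in $u$ off the analytic arcs $u(\partial X_-)$. It is continuous
across these arcs, because $m=0$ on the boundary, and hence it is meromorphic there too.
By symmetry it is meromorphic in $v$.

The only poles come from $\infty_\pm$ and are as in a). Holomorphic functions extend
across the totally real plane $u=\bar v$, so $R_*$ is defined on all of $M$. Lemma 3
gives c). Stokes' theorem for $m\,du$ gives $uv\to t_*/\pi$ at $\infty_-$, which is d).

By construction the zero divisor of the numerator is the direct image of $X$. Every
component of $X$ contains $\infty_-$ or $\infty_+$, and there the zero is simple by
(\ref{tube}). So the divisor is reduced and $k$ is generically injective.

Finally, $R_*\circ\rho=\bar R_*$. A real point of $Y$ has two distinct preimages $P$ and
$\rho P$, so it is singular. Thus the zeros and poles of $R_*$ on each real plane are
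isolated, and c) implies b). This proves Proposition 2.

\vskip2mm
{\bf 4.2. Counting the singular points.}

Let $F_*$ be the numerator of $R_*$. Denote by $c_P$ the order of the pole at $P\in X$ of
the Poincar\'e residue of $du\wedge dv/F_*$. As is classical, $c_P$ equals twice the
$\delta$-invariant of the branch at $P$ plus its intersection numbers with the other
branches through $k(P)$.

For $P\in X_-$ let $d_P$ be the local degree of $u+\bar v:X_-\to\C/\Gamma$ over $0$.
Precisely, it is the signed number of preimages near $P$, averaged over a small circle
about $0$, in the limit as the circle shrinks. It vanishes unless $k(P)$ is real. If
$u+\bar v=\gamma$ at $P$, then $2\pi d_P$ is the increment of $\arg(u+\bar v-\gamma)$ along
an infinitesimal circle about $P$, or a half-circle when $P\in\partial X_-$. Put
$$
e_P=c_P+d_P\ \ \mbox{in the interior},\qquad e_P=\tfrac12c_P+d_P\ \ \mbox{on the boundary}.
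$$
An interior point with $c_P=1$ and $d_P=-1$ will be called a {\it good node}.

\begin{lemma}
1) We have $e_P\ge0$, with equality only if $c_P=0$ or $P$ is a good node. If
$P\in\partial X_-$ and $k(P)$ is real, then the branches at $P$ and $\rho P$ are tangent
and $e_P\ge\frac12$.

2) We have
\begin{equation}
\sum_{P\in X_-\setminus\{\infty_-\}}e_P=\sum_{z\in\frac12\Gamma/\Gamma}\nu(z)+\chi(X_-)-2 .
\label{count}
\end{equation}
\end{lemma}

A proof of Lemma 4.

1) We may assume that $k(P)$ is real. Let the branch have multiplicity $\mu$ and local
parameter $s$. The branch at $\rho P$ gives $c_P\ge\mu^2$. A generic real component of
$u+\bar v-\gamma$ has the form $\re(as^\mu)+O(|s|^{\mu+1})$ with $a\ne0$. It has $2\mu$
zeros on a small circle, so $|d_P|\le\mu$ in the interior.

On the boundary take $s$ real along $\partial X_-$. Then $v(s)=\overline{u(\bar s)}$ and
$$
u+\bar v-\gamma=2a\re(s^\mu)+O(|s|^{\mu+1}).
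$$
Hence $|d_P|\le\mu/2$. The tangent line $\C(a,\bar a)$ is $\rho$-invariant, so
$c_P\ge\mu^2+1$. These inequalities give 1).

2) Let $Z$ be a contour around $\infty_-$ on which $\bar v$ runs along a large
parallelogram at distance at least $\varepsilon$ from $\Gamma$. Let $n$ be the number of
enclosed lattice points. Let $X'$ be $X_-$ with the disc bounded by $Z$ removed. All counts
below have weight $\frac12$ on $\partial X_-$.

The homotopies $u-s\bar m$ and $2u-s\bar m$, $0\le s\le1$, are constant on $\partial X_-$.
During each of them the total winding number of $Z\subset\partial X'$ about the points of
$\Gamma$ changes from $-1$ to $-n$. It follows that the antiholomorphic map $\bar v$ takes
values in $\Gamma$ at $n-\nu(0)$ points of $X'$, and that
\begin{equation}
\sum_{X'}d_P=\sum_{z\in\frac12\Gamma/\Gamma}\nu(z)-n .
\label{deg}
\end{equation}
The map $u$ takes values in $\Gamma$ at $\nu(0)-1$ points of $X'$.

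Now consider the residue $\omega_*=dv/\partial_uR_*$ of $du\wedge dv/R_*$. On $Z$ it equals
$(t_*/\pi+o(1))|v|^{-2t_*}dv/v$ by (\ref{tube}), so it winds like a differential with a
simple pole. Its total order on $X'\cup\rho X'$ is therefore $2-\chi(X)$. By symmetry,
$$
(\nu(0)-1)+(n-\nu(0))-\sum_{X'}c_P=1-\chi(X_-),
$$
where the sum is weighted. Together with (\ref{deg}) this gives (\ref{count}) for every
large $Z$. This proves the lemma.

\vskip2mm
{\bf 4.3. Three comparison surfaces.}

{\it Case I: $\kappa\ne0$ and $t_\kappa<2$.} We use two known results.

First, $\varphi_t$ is of class $C^{1,1}$ off the origin, $\Omega_t$ is connected, and
$\partial\db\varphi_t=1_{\Omega_t}-t\delta_0$ (see \cite{RW,GR}).

Second, Sakai's theorem \cite{Sa} concerns an open set which near a boundary point carries a
holomorphic function with continuous boundary values $\bar z$. It gives four possibilities.
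The point is degenerate, that is, nearby the complement is a subset of an analytic arc. Or it
is a regular point of an analytic boundary arc, or an inward cusp, or a double point where two
distinct regular analytic boundary arcs touch. In our situation the holomorphic function is
$\bar z-\partial\varphi_t$.

Let $\Omega$ be the interior of the closure of $\Omega_{t_\kappa}$. This only fills in the
degenerate points, which form a null set. Let $X_-$ be $\Omega$ completed by its boundary
curves, each double point being counted twice. With $u=z$, $m=\partial\varphi_{t_\kappa}$ and
$\sigma(z)=-z$ it is a quadrature surface of area $t_*=t_\kappa$. Its double $X$ is the curve
meant in Theorem 1.

By its definition $\varphi_t$ is increasing and convex in $t$, hence continuous in $t$. The
maximum principle gives $\max_{|z-p|=\delta}\varphi_t\ge\delta^2$ for $p\in\Omega_t$ and small
$\delta$. Letting $t\downarrow t_\kappa$, we see that $A,B\in\bar\Omega$. Letting
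$t\uparrow t_\kappa$, we see that $\varphi_{t_\kappa}$ vanishes at one of these points, say at
$A$. A point of order two lying on $\partial\Omega$ must be a double point. Therefore four
smooth branches of $Y$ pass through $\kappa$, two from $A$ and two from $B$.

Let $b$ of the points $A,B,C$ lie on $\partial\Omega$. Put $\epsilon=1$ if $C\in\bar\Omega$ and
$\epsilon=0$ otherwise. We estimate the left side of (\ref{count}) from below.

-- If $A$ is interior, then $c_A\ge3$ and $d_A\ge-1$, so $A$ contributes at least $2$.

-- If $A$ is a double point, then both of its preimages have $c_P\ge4$ and $d_P\ge-\frac12$, so
$A$ contributes at least $3$. The same two estimates hold for $B$.

-- If $C$ is a double point, it contributes at least $1$.

So the left side is at least $4+b$.

On the right side, $\nu\le2$ and $\nu(0)=1+\epsilon$. The involution $\sigma$ has
$3+\epsilon-b$ fixed points on $X_-$, and $\chi(X_-/\sigma)\le1$. So the right side is at most
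$$
(7+\epsilon)+\big(2-(3+\epsilon-b)\big)-2=4+b .
$$
Hence all these estimates are equalities. In particular $X_-/\sigma$ is a disc, and all the
remaining points with $c_P>0$ are good nodes.

We need the following observation. Let $m=\partial\varphi$ near an interior point $A$ of order
two, with $\varphi$ real. Then $u+\bar v=2z-\frac12\nabla\varphi$ and $\Delta\varphi=4$. If the
Hessian of $\varphi$ at $A$ is positive definite, then $d_A=1$. If it is semidefinite and
degenerate, then the branch is tangent to its conjugate. Both branches are $\sigma$-invariant,
so their contact has order at least $3$, and $c_A\ge5$. Thus
\begin{equation}
{\rm Hess}\,\varphi(A)\ge0\quad\mbox{implies}\quad e_A\ge4 .
\label{hess}
\end{equation}
If our point $A$ were interior, it would be a minimum of $\varphi_{t_\kappa}$ with $e_A=2$. So
$A\in\partial\Omega$, and $X$ has genus $2+\epsilon-b\le2$.

Map the disc $X_-/\sigma$ conformally onto the right half-plane, sending $A$ to $\infty$. By
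reflection we obtain a meromorphic function $g$ of degree two on $X$.

\vskip1mm
{\it Case II: $\kappa\ne0$ and (\ref{crit}) holds.} Let $G$ be a real solution of
$\partial\db G=1-2\delta_0$ on $T_\kappa$. Since $\partial^2G=\frac2\pi(\wp+\eta)$, condition
(\ref{crit}) says that ${\rm Hess}\,G\ge0$ at one of the two points, say at $A$.

This case includes $t_\kappa=2$. Indeed, then we may assume that $\varphi_t(A)=0$ for all $t<2$.
The functions $\varphi_t\le G-\min G$ increase to a solution of (\ref{obst}) with $t=2$. This
solution must be $G$ plus a constant, so $A$ is a minimum of $G$.

Take $X_-=T_\kappa$ and $m=\partial G$, so that $t_*=2$. The right side of (\ref{count}) is $6$.
We have $e_B\ge2$, and $e_A\ge4$ by (\ref{hess}). Hence $c_B=3$. Moreover either $c_A=3$, or
$c_A=5$, $d_A=-1$ and the contact has order $3$. All the remaining points with $c_P>0$ are good
nodes. Put $g=1$ on $X_-$ and $g=-1$ on $X_+$.

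\vskip1mm
{\it Case III: $\kappa=0$.} Here we use one of Krichever's elliptic soliton curves \cite{Kr}.
In this case only, let $\wp,\zeta,g_2$ refer to $\Gamma$, and let $\zeta(u)-\eta u-\pi\bar u$ be
periodic. Let $X_-$ be the double cover $y^2=\wp(u)-E$ of $\C/\Gamma$, and put
$$
\pi v=\zeta(u)-\eta u+y,\qquad \sigma(u,y)=(-u,-y),\qquad E=2\eta+2\pi e^{i\theta}.
$$
One of the two points over $0$ is $\infty_-$. At the other, $P_0$, we have
$$
v=e^{i\theta}u+\beta u^3+O(u^5),\qquad \pi\beta=E^2/8-g_2/24 .
$$
The mean of $\re(\beta e^{-2i\theta})$ over $\theta$ is $\pi/2$. So we can choose $\theta$ such
that this quantity is positive and $X_-$ is smooth of genus two. For $u=ie^{-i\theta/2}s$ we get
$$
u+\bar v=ie^{-i\theta/2}\big(s-\bar s+\bar\beta e^{2i\theta}\bar s^3+O(|s|^5)\big).
$$
Hence $d_{P_0}=1$ and $c_{P_0}\ge3$. The right side of (\ref{count}) is $4$. So $c_{P_0}=3$, and
all the remaining points with $c_P>0$ are good nodes. Again $t_*=2$, and we put $g=1$ on $X_-$ and
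$g=-1$ on $X_+$.

\vskip1mm
Let $l_P$ denote the order of contact of the branches at $P$ and $\rho P$. We have proved

\begin{proposition}
In each of the three cases $g\circ\rho=-\bar g$, and $\re g>0$ in the interior of $X_-$. Every
point $P\in X_-$ at which $c_P>0$ or $g=\infty$ lies on a smooth branch, has a real image, and is
of one of the following types:

(i) $k(P)=\kappa$, $c_P\le4$, and $g$ is regular;

(ii) $P$ is interior, $c_P=l_P=1$, and $d_P<0$;

(iii) $P$ is interior, $k(P)=\kappa$, $c_P=5$, $l_P=3$, and $d_P<0$;

(iv) $P\in\partial X_-$, $k(P)=\kappa$, $c_P=4$, $l_P=2$, $d_P<0$, and $g$ has a simple pole;

(v) $P\in\partial X_-$, $c_P=l_P=2$, $d_P<0$, and $g$ is regular with $dg\ne0$.

In types (iii) and (iv) exactly two further branches pass through $\kappa$, both transversal to
the branch at $P$.
\end{proposition}

\sect{\S 5. The lower bound and the extremal potentials}

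Put $t_0=2$.

\begin{theorem}
If $\dim_\C K_\kappa\ge4$, then $\int_T|U|^2\ge\pi t_\kappa$. If $t_\kappa<2$, equality is
attained, and every potential attaining it has the curve $Y$ of Case I as its spectrum.
\end{theorem}

By Proposition 1, the theorem follows from Propositions 4 and 5 below.

\vskip2mm
{\bf 5.1. The comparison.}

\begin{proposition}
Let $X_-$ be one of the surfaces of \S 4.3. Let $R$ be admissible of mass $t\le t_*$, and let its
numerator vanish to order at least $4$ at $\kappa$. Then $t=t_*$. In Case I, moreover, $R=R_*$.
\end{proposition}

A proof of Proposition 4.

The function $\Phi=R/R_*$ has at most a simple pole along $Y$ and no other poles. It is
nonnegative on the real planes. Let $\omega$ be the Poincar\'e residue of $\Phi\,du\wedge dv$,
regarded as a meromorphic differential on $X\setminus\{\infty_\pm\}$. We have
$\rho^*(g\omega)=\overline{g\omega}$. We claim that
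\begin{equation}
\re\res\nolimits_P(g\omega)\le0\qquad\mbox{for all }P .
\label{sign}
\end{equation}
By symmetry it suffices to consider the points of Proposition 3. At points of type (i) the form
is regular.

At a point of any other type let $k(P)=(u_0,v_0)$, and introduce coordinates by
$$
u-u_0=e^{i\theta}(x+iy),\qquad v-v_0=-e^{-i\theta}(x-iy).
$$
The real points are those with $x,y\in\R$. Also
$$
du\wedge dv=2i\,dx\wedge dy,\qquad u+\bar v-\gamma=2ie^{i\theta}(\im x+i\im y).
$$
Choose $\theta$ so that the branch is a graph $y=q(x)$, with $q'(0)=0$ if $l=l_P>1$. The
conjugate branch is $y=q^*(x)=\overline{q(\bar x)}$. Write
$$
(q-q^*)/2i=bx^l+O(x^{l+1}),\qquad b\in\R\setminus\{0\}.
$$
At a boundary point, $\partial X_-$ is given by $\re x=0$. Replacing $\theta$ by $\theta+\pi$ if
necessary, we may assume that $X_-$ is the side $\re x\ge0$.

The function $\im x+i\im q(x)$ is purely imaginary only for real $x$, and there it equals
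$ibx^l+\dots$. Hence $d_P=-\mathop{\rm sign}b$ in types (ii) and (iii), and
$d_P=-\frac12\mathop{\rm sign}b$ in types (iv) and (v). So $b>0$ in every case.

Write $\Phi=\Psi/((y-q)(y-q^*))$. Then $\Psi\ge0$ for real $x,y$, and
$$
\omega=-\frac{\Psi(x,q(x))\,dx}{(q-q^*)/2i}.
$$
In types (ii) and (v) the function $\Psi$ is holomorphic, and we put $a_P=\Psi(0,0)\ge0$.

In types (iii) and (iv), $\Psi$ is a quotient of two holomorphic functions. The numerator
vanishes to order at least $4$. The denominator vanishes to order exactly $2$, also when
restricted to the axis $y=0$. Since $q=O(x^2)$,
$$
\Psi(x,q(x))=\Psi(x,0)+O(x^3)=a_Px^2+O(x^3),\qquad a_P\ge0 .
$$

In type (iv) we have $g=\alpha/x+O(1)$. In type (v) we have $g=g(P)+\alpha x+O(x^2)$ with $g(P)$
imaginary. In both cases $\alpha>0$. In type (v) the residue of $\omega$ is real, because
$\Psi(x,q(x))=\Psi(x,0)+O(x^2)$. Consequently
$$
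\re\res\nolimits_P(g\omega)=
\begin{cases}
-a_P\re g(P)/b&\mbox{in types (ii), (iii)},\\
-a_P\,\alpha/b&\mbox{in types (iv), (v)}.
\end{cases}
$$
This proves (\ref{sign}).

On the contours $Z$ of Lemma 4, formula (\ref{tube}) and condition d), applied to $R$ and $R_*$,
give
\begin{equation}
\omega=\Big(\frac{t_*-t}\pi+o(1)\Big)|v|^{2(t-t_*)}\frac{dv}v .
\label{end}
\end{equation}
Since $t\le t_*$, the integrals of $g\omega$ over $Z$ and $\rho Z$ tend to zero. By the residue
theorem and (\ref{sign}), all the numbers $a_P$ vanish.

In particular, $v\omega/dv$ is holomorphic in a punctured neighborhood of $\infty_-$. It tends to
zero on the contours, so it extends to $\infty_-$ with a zero there. If $t<t_*$, then (\ref{end})
shows that its winding number on $Z$ is zero, which is a contradiction. Hence $t=t_*$.

Now consider Case I. In type (v), $\Psi\ge0$ and $\Psi(0,0)=0$ imply $d\Psi(0,0)=0$. Thus $\omega$
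is holomorphic on all of $X$. It vanishes at the two points coming from $A$. If
$B\in\partial\Omega$, the genus of $X$ is at most one. If $B\in\Omega$, the genus is at most two,
and $\omega$ also vanishes at the two points coming from $B$, where $c_P=3$. In both cases
$\omega$ has too many zeros, so $\omega=0$.

Therefore $\Phi$ is entire. By c) and the maximum principle on bidiscs, $\Phi\to1$ as
$r\to\infty$. Hence $\Phi=1$. This proves Proposition 4.

\vskip2mm
{\bf 5.2. The finite-zone potentials.}

\begin{proposition}
In Case I there is a smooth potential with $\int_T|U|^2=\pi t_\kappa$ and $\dim_\C K_\kappa\ge4$.
\end{proposition}

A proof of Proposition 5.

We use the Baker--Akhiezer construction, as in \cite[\S 4]{T}. Let $p\le2$ be the genus of $X$,
and let $P_0,\dots,P_p$ be the fixed points of $\sigma$ in $X_-$. The double cover $g$ is branched
exactly over the values $g(P_n)$ and $-\overline{g(P_n)}$. So there is a meromorphic function $h$
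on $X$ with
$$
h^2=\prod_{n=0}^p\frac{g-g(P_n)}{g+\overline{g(P_n)}} .
$$
It is odd under $\sigma$ and has modulus one on $\partial X_-$. Hence
$h\cdot\overline{h\circ\rho}=-1$. On the bundle $L={\cal O}(P_0+\dots+P_p)$ the formula
$Js=\overline{s\circ\rho}/h$ therefore defines an antilinear lift of $\rho$ with $J^2=-1$.

Near $\infty_\pm$ put $E_z=e^{\pi i(u\bar z+vz)}$, using the branches with
$u(\infty_-)=v(\infty_+)=0$. Consider the sections $s$ of $L$ over $X\setminus\{\infty_\pm\}$ for
which $s/E_z$ is regular at $\infty_\pm$. They are the sections of a line bundle $L_z$ of degree
$p+1$, and $J$ acts on them.

For any $P$ the space $H^0(L_z(-P-\rho P))$ is quaternionic. Its complex dimension is at most one,
because the degree is $p-1$ and $p\le2$. So this space is zero. It follows that $L_z$ has no base
points and that evaluation at $\infty_\pm$ is an isomorphism $H^0(L_z)\to\C^2$ for every $z$.

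Fix a frame of $L$ near $\infty_-$, and use its image under $J$ near $\infty_+$. Let $\psi_1$ be
the section for which $\psi_1/E_z$ equals $1$ at $\infty_-$ and $0$ at $\infty_+$. Put
$\psi_2=J\psi_1$. These sections depend real analytically on $z$.

The derivative $\db\psi_1$ is a section of $L_z$ vanishing at $\infty_-$. Hence
$\db\psi_1=U\psi_2$ for a smooth function $U$. Applying $J$ gives the second equation of
(\ref{dirac}). For $z_0\in\Lambda$ the function $E_{z_0}$ is single-valued on
$X\setminus\{\infty_\pm\}$, so $\psi(z+z_0)=E_{z_0}\psi(z)$ by uniqueness. Thus $U$ is periodic and
its spectrum contains $Y$. Comparing the conditions d) gives $\int|U|^2=\pi t_\kappa$.

The four points over $\kappa$ give four elements of $K_\kappa$. A linear relation among them would
also hold for the values of all $\partial^n\psi_1$ and $\db^n\psi_2$ at $z=0$. These derivatives
span the sections of $L$ with arbitrary poles at $\infty_\pm$, and such sections take arbitrary
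values at four points. So the four solutions are independent.

This proves Proposition 5 and Theorem 2.

\sect{\S 6. The Willmore functional}

A proof of Theorem 1.

Statement 1) follows from Lemma 1 and Theorem 2. Statement 2) follows from Theorem 2 and Lemmas 1
and 2.

We saw in Case II that $t_\kappa=2$ implies (\ref{crit}). Conversely, let (\ref{crit}) hold. Then
Proposition 4, applied to the surface of Case II, gives $\int|U|^2\ge2\pi$ whenever
$\dim_\C K_\kappa\ge4$. By Proposition 5 this excludes $t_\kappa<2$. This proves Theorem 1.

\vskip2mm
We give two examples. Let $\Lambda$ be similar to $\Z+\tau\Z$, with $\tau=a+ib$.

For $a=0$ and $1\le b\le\sqrt3$, take the sublattice generated by the diagonals. Then $\Omega_t$ is
a disc until it reaches $A$ and $B$. This gives $4\pi t_\kappa=\pi^2(b+1/b)$, the energy of the
product of two circles.

Next let $b\to\infty$. If $T_\kappa$ is similar to $\C/(\Z+\tau'\Z)$, the inequality
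$|\wp+\eta|\le\pi/2$ reads
$$
\big|1+\pi^{-1}\im\tau'\,(\log\vartheta_1)''\big|\le1 .
$$
Put $q=e^{\pi i\tau'}$. Up to $O(q^2)$, the values of $(\log\vartheta_1)''$ at $\frac12$,
$\frac{\tau'}2$ and $\frac{1+\tau'}2$ are $-\pi^2$, $8\pi^2q$ and $-8\pi^2q$. One of the three covers
has $\tau'=2\tau$ and $C=\frac{\tau'}2$. The other two have $\tau'=\frac\tau2$ and
$\tau'=\frac{\tau+1}2$, with $C=\frac12$. So for fixed $a$ and large $b$,
$$
w(T)=8\pi\ \ \mbox{if}\ 0<|a|<\tfrac14,\qquad w(T)<8\pi\ \ \mbox{if}\ \tfrac14<|a|\le\tfrac12 .
$$

Theorem 1 also gives the spectral proof of the Willmore inequality in $\R^3$ which was the aim of
\cite{T}. The proof is independent of \cite{MN,NW}.

\begin{corollary}
For every $T$ we have $w(T)\ge2\pi^2$.
\end{corollary}

A proof of Corollary 1.

We show that $t_\kappa\ge\pi/2$. Rotate $T_\kappa$ so that a shortest period $\ell$ is positive. For
$t\le s_0=\pi\ell^2/4$ the domain $\Omega_t$ is a disc containing no point of order two. This
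settles the case $\ell^2\ge2$.

Let $\ell^2<2$. For $s_0\le s\le\pi/2$ put $y_s=2s/(\pi\ell)$, so that $\ell/2\le y_s\le1/\ell$. The
cylinder $|\im z|<y_s$ is embedded in $T_\kappa$. Let $G_s$ be its Green function, extended by zero
and normalized so that $\partial\db G_s+\delta_0$ is the harmonic measure from $0$. The density of
this measure on the boundary is at most
$$
\frac1{2\ell}\sum_{n\in\Z}\frac1{\cosh(2\pi ny_s/\ell)}\le
\frac1{2\ell}\sum_{n\in\Z}\frac1{\cosh\pi n}<\frac{0.6}\ell<\frac{dy_s}{ds}.
$$
Therefore $\varphi_{s_0}+\int_{s_0}^{\pi/2}G_s\,ds$ satisfies (\ref{obst}) with $t=\pi/2$. It
vanishes on the circle $\im z=1/\ell$. This circle contains two of the points $A,B,C$, and hence
$A$ or $B$. This proves the corollary.

\vskip2mm
{\bf Final remark.}

For an arbitrary normal bundle of degree zero, the fourfold point moves from $\kappa$ to a general
real point of $M$. Proposition 1 still applies, but we have not found comparison curves for such
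points. We also do not claim that $w(T)$ is attained inside $\R^3$.

\end{document}
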